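\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\newtheorem{example}[definition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\Cur}{\mathcal{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Equidistribution for holomorphic correspondences]{Equidistribution in the dynamics of holomorphic correspondences on compact Riemann surfaces}
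\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Brolin--Lyubich theorem for every holomorphic correspondence on a compact Riemann surface whose orbits do not grow polynomially. If a point has at least as many preimages as images, then there is a canonical measure that describes, on average, the iterated preimages of every point outside a polar set, and no other non-atomic probability measure is invariant under pull-back. We also prove two conjectures of Dinh, Kaufmann and Wu on correspondences with equal degrees, under a hypothesis weaker than theirs: preimages equidistribute exactly outside the orbit of a finite set, and asymptotically half of the periodic points are repelling and half are attracting, each half being equidistributed.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}\label{S:intro}

For a rational map of degree at least $2$, a single probability measure describes both the iterated preimages of a non-exceptional point and the periodic points \cite{Brolin, FLM, Lyubich}. This paper asks how much of this survives for an arbitrary algebraic multi-valued map of a compact Riemann surface $X$.

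A \emph{holomorphic correspondence} $F$ on $X$ is given by a finite sum $\sum m_i\Gamma_i$, where $m_i\in\Z_+$ and each $\Gamma_i\subset X\times X$ is an irreducible curve that projects onto both factors. Let $Y$ be the disjoint union of the normalizations of the $\Gamma_i$, each repeated $m_i$ times. Let $\pi_1,\pi_2:Y\to X$ be the projections, and let $d_0$ and $d_t$ be their respective degrees. Counting multiplicities, a point $x$ has $d_0$ images $F(x)=\pi_2(\pi_1^{-1}\{x\})$ and $d_t$ preimages $F^\dagger(x)=\pi_1(\pi_2^{-1}\{x\})$. Measures are pulled back by $F^*\nu=(\pi_1)_*\pi_2^*\nu$, and $\nu$ is \emph{$F^*$-invariant} if $F^*\nu=d_t\nu$. After replacing $F$ by its adjoint $F^\dagger$ if necessary, we have $d_t\ge d_0$. The basic theorem for unequal degrees is the following.

\begin{result}[Dinh--Sibony, \cite{DS}]\label{R:DS}
If $d_t>d_0$, then there is an $F^*$-invariant probability measure that charges no polar set and is the limit of $d_t^{-n}(F^n)^*\nu$ whenever $\nu$ is a smooth probability measure, or a Dirac mass at a point outside a certain polar set.
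\end{result}

Londhe \cite{Londhe} proved a Poincar\'e recurrence theorem for any $F^*$-invariant probability measure that charges no polar set, and obtained such measures from Result~\ref{R:DS}. The proof of that result rests on the gap between the two degrees. It therefore says nothing about Hecke correspondences, finite sets of M\"obius maps, the matings of Bullett and Penrose, or a general curve of bidegree $(d,d)$.

\begin{question}\label{Q:main}
Suppose $d_t=d_0$. Does $F$ have a canonical $F^*$-invariant measure? Does this measure describe the preimages of points and the periodic points?
\end{question}

Answers are known for several classes: M\"obius maps \cite{Furstenberg}, modular correspondences \cite{ClozelOtal, ClozelUllmo}, correspondences with a suitable repeller \cite{BS}, and the families studied in \cite{Matus, Hemmingsson}. The most general one is due to Dinh, Kaufmann and Wu \cite{DKW}. They call $F$ \emph{weakly modular} if $\pi_1^*m_1=\pi_2^*m_2$ for some probability measures $m_1,m_2$. If $F$ is not weakly modular, they show that the normalized pull-backs of smooth probability measures have a common limit. Bella\"iche \cite[Introduction]{Bellaiche} predicted that this holds for every $F$ that has an infinite grand orbit. An irrational rotation of the sphere shows that a few more correspondences must be set aside.

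\begin{definition}\label{D:elem}
Let $N_F(n)$ be the number of points that can be reached from a generic point of $X$ in at most $n$ steps, each step being an application of $F$ or of $F^\dagger$. We call $F$ \emph{elementary} if $N_F(n)$ is bounded by a polynomial in $n$.
\end{definition}

Elementary correspondences are very special. Either all their grand orbits are finite, or they come, through finite maps, from a virtually nilpotent group of automorphisms of the sphere or of a torus (Proposition~\ref{P:elem}). Our first theorem covers all other correspondences.

\begin{theorem}\label{T:main}
Let $F$ be a non-elementary holomorphic correspondence on a compact Riemann surface $X$, with $d_t\ge d_0$. There is an $F^*$-invariant probability measure $\mu_F$ with the following properties.
\begin{enumerate}[label=$(\alph*)$]
\item There is a set $\mathcal N\subseteq\Z_+$ of density one such that, for every smooth probability measure $\nu$, we have $d_t^{-n}(F^n)^*\nu\to\mu_F$ as $n\to\infty$ in $\mathcal N$.
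\item For every $a\in X$ outside a polar set,
\[
 \frac1n\sum_{k=0}^{n-1}d_t^{-k}(F^k)^*\delta_a\to\mu_F\quad\text{as }n\to\infty .
\]
\item Every non-atomic $F^*$-invariant probability measure is equal to $\mu_F$. If $\mu_F$ has an atom, then it is carried by a finite grand orbit.
\end{enumerate}
\end{theorem}

Part~$(a)$ establishes the corrected form of Bella\"iche's prediction, up to a set of times of density zero. By part~$(c)$, there is at most one measure to which the recurrence theorem of \cite{Londhe} applies.

Our other results concern two conjectures made in \cite[Section~1]{DKW} for correspondences that are not weakly modular. The first is that the preimages of a point equidistribute unless the point lies in the orbit of a finite exceptional set. This was proved in \cite{DKW} when no critical value is periodic. The second is that about half of the periodic points are repelling and half are attracting, the two halves being equidistributed with respect to the measures attached to $F$ and to $F^\dagger$. Towards this, Luo \cite{Luo} showed that the graphs of the iterates equidistribute, and Matus de la Parra \cite{Matus} proved the equidistribution of periodic points for one family of matings. We prove both conjectures, and under a weaker hypothesis.

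\begin{definition}
A finite measure $m$ on $X$ is \emph{branch-invariant} if $\pi_1^*m=\pi_2^*m$.
\end{definition}

This condition, which also appears in \cite{Bellaiche}, says that each local branch of $F$ preserves $m$. There is no branch-invariant probability measure if $F$ is not weakly modular, or if $d_t\neq d_0$.

\begin{theorem}\label{T:exc}
Suppose that $d_t\ge d_0$ and that $F$ has no branch-invariant probability measure. Then $d_t^{-n}(F^n)^*\nu$ converges, for every smooth probability measure $\nu$, to a measure $\mu_F$ that is independent of $\nu$ and charges no polar set. There is a largest finite set $\Exc$, possibly empty, with $F^\dagger(\Exc)\subseteq\Exc$. Moreover,
\[
 d_t^{-n}(F^n)^*\delta_a\to\mu_F\quad\text{if and only if}\quad a\notin\bigcup_{n\ge0}F^n(\Exc).
\]
\end{theorem}

It follows that $\supp(\mu_F)$ lies in every uncountable closed backward invariant set. In dimension one, this is the sharper description of the support that is anticipated at the end of \cite[Section~1]{Londhe}.

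In the next theorem, periodic points are counted as fixed points of the branches of $F^n$; see Section~\ref{SS:paths}.

\begin{theorem}\label{T:per}
Under the hypotheses of Theorem~\ref{T:exc}, let $\mathrm{Rep}_n$ and $\mathrm{Att}_n$ denote the repelling and the attracting periodic points of period $n$. Then
\[
 d_t^{-n}\sum_{z\in\mathrm{Rep}_n}\delta_z\to\mu_F,\qquad
 d_t^{-n}\sum_{z\in\mathrm{Att}_n}\delta_z\to
 \begin{cases}\mu_{F^\dagger}&\text{if }d_t=d_0,\\ 0&\text{if }d_t>d_0.\end{cases}
\]
The other isolated periodic points of period $n$ have total multiplicity $o(d_t^n)$.
\end{theorem}

For $d_t>d_0$, statements of this kind go back to Dinh \cite{Dinh} for polynomial correspondences; see also \cite{DNT}. The case of interest here is $d_t=d_0$.

Let us indicate where the difficulties lie. The method of \cite{DKW} is to find a spectral gap on the Sobolev space $W^{1,2}$. In the setting of Theorem~\ref{T:main} no gap is available, and we prove a rigidity statement instead: a correspondence with a non-constant invariant function in $W^{1,2}$, or with two branch-invariant probability measures, is elementary. In Theorems~\ref{T:exc} and~\ref{T:per} there is a gap, but $F^n$ may have about $nd_t^n$ ramification points. Lyubich's count of inverse branches on a fixed disc then gives nothing, so we work on discs that shrink with $n$.

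\begin{remark}
Theorem~\ref{T:exc} shows that the set $\mathcal N$ and the averages in Theorem~\ref{T:main} can only be needed when $F$ has a branch-invariant probability measure. We do not know whether they are ever needed.
\end{remark}

\section{Fundamental definitions}\label{S:def}

From now on we write $d=d_t$ and assume $d_0\le d$. We fix conformal metrics on $X$ and $Y$ and write $|x-y|$ for the distance. We scale them so that all distances are at most $1/e$, and put distinct components of $Y$ at distance $1/e$. Let $\omega$ be the normalized area measure of $X$, and set $\mu_n=d^{-n}(F^n)^*\omega$. We fix a finite set $C\subset X$ that has at least three points and contains the critical values of $\pi_1$ and $\pi_2$. The local degree of $\pi_i$ at $w$ is $e_i(w)$. The letter $A$ denotes constants that depend only on these data. We write $\nu(\phi)$ for $\int\phi\,d\nu$.

\subsection{Paths and transfer operators}\label{SS:paths}

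A \emph{path} of length $n$ consists of points $w_1,\dots,w_n\in Y$ and $x_0,\dots,x_n\in X$ with $\pi_2(w_k)=x_{k-1}$ and $\pi_1(w_k)=x_k$. Let $Y_n$ be the normalization of the curve of all such paths. We regard $w_k$ and $x_k$ as holomorphic maps on $Y_n$, and put $p_n=x_0$ and $q_n=x_n$. These two maps have degrees $d^n$ and $d_0^n$, and $(q_n,p_n)$ parametrizes the graph of $F^n$. If $a$ and $b$ are the local degrees of $p_n$ and $q_n$ at a point of $Y_n$, then
\begin{equation}\label{E:degrees}
 \frac ba=\prod_{k=1}^n\frac{e_1(w_k)}{e_2(w_k)} .
\end{equation}
The local degrees of $p_n$ at the points lying over a given path add up to $\prod e_2(w_k)$.

An \emph{isolated periodic point of period $n$} is an isolated solution $w\in Y_n$ of $p_n(w)=q_n(w)$. We count it with its multiplicity and place it at $z=p_n(w)$. It is \emph{repelling} or \emph{attracting} according as $|dp_n/dq_n|(w)\in[0,\infty]$ is greater or less than $1$.

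For a function $h$ on $Y$, let $(\pi_i)_*h$ be its sum over the fibres of $\pi_i$, with multiplicities. This operation preserves continuity, and $\pi_i^*$ on measures is its dual. Put
\[
 P\phi=d^{-1}(\pi_2)_*(\phi\circ\pi_1),\qquad Q\phi=d_0^{-1}(\pi_1)_*(\phi\circ\pi_2).
\]
Both operators preserve $W^{1,2}(X)$, and $d^{-1}F^*$ is dual to $P$. Moreover $P$ is the transition operator of the random path in which $w_k\in\pi_2^{-1}\{x_{k-1}\}$ is chosen with probability $e_2(w_k)/d$. We write $\Prob_x$ and $\mathbb E_x$ for its law and expectation when $x_0=x$.

We also use the positive operator on $L^2(\omega)$ given by
\[
 Tf(x)=d^{-1}\sum_g|g'(x)|\,f(g(x)),
\]
where $g$ runs over the $d$ local branches of $F^\dagger$ at $x\notin C$. Put $f^{(i)}=(f\circ\pi_i)|\pi_i'|$. With the area on $Y$ scaled like that on $X$, a change of variables gives
\begin{equation}\label{E:T}
 \|f^{(1)}\|_2^2=d_0\|f\|_2^2,\quad \|f^{(2)}\|_2^2=d\|f\|_2^2,\quad
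 \langle Tf,h\rangle=d^{-1}\langle f^{(1)},h^{(2)}\rangle .
\end{equation}
Hence $\|T\|\le\sqrt{d_0/d}\le1$. Note that $|\nabla P\phi|\le T|\nabla\phi|$.

\subsection{Elementary correspondences}

The number of points reached from $x$ in at most $n$ steps equals $N_F(n)$ for all but finitely many $x$. So $F$ is elementary as soon as this number grows polynomially for uncountably many $x$. The rest of this subsection explains Definition~\ref{D:elem} and is not used later.

\begin{result}[Trofimov, \cite{Trofimov}]\label{R:Trofimov}
A connected, locally finite, vertex-transitive graph $V$ of polynomial growth has an $\operatorname{Aut}(V)$-invariant partition into finite blocks such that the group induced on the set of blocks is finitely generated, is virtually nilpotent, and has finite stabilizers.
\end{result}

\begin{proposition}\label{P:elem}
Let $F$ be elementary. There are a compact Riemann surface $Z$, a virtually nilpotent group $\Lambda\subseteq\operatorname{Aut}(Z)$, a finite subgroup $\Phi\subseteq\Lambda$ and a non-constant holomorphic map $f:X\to Z/\Phi$ such that each $(f\times f)(\Gamma_i)$ is the projection of the graph of an element of $\Lambda$.
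\end{proposition}

\begin{proof}
Let $\mathbb K$ be an algebraic closure of the function field $\C(X)$. Let $V$ be the grand orbit of the tautological point $o\in X(\mathbb K)$, viewed as a graph. Its balls have $N_F(n)$ vertices. The group $G$ of $\C$-automorphisms of $\mathbb K$ that preserve $V$ is transitive on $V$, and the stabilizer of $o$ is $K=\operatorname{Gal}(\mathbb K/\C(X))$. Let $N$ be the kernel of the action of $G$ on the blocks of Result~\ref{R:Trofimov}. Then $N\cap K$ is closed in $K$ and has finite index in both $K$ and $N$. So the fixed field of $N$ is the function field of a curve $Z$. Let $\Lambda$ and $\Phi$ be the images of $G$ and $K$ in $\operatorname{Aut}(Z)$. The inclusion $\C(Z)^\Phi\subseteq\C(X)$ defines $f$. The assertion follows because each neighbour of $o$ has the form $g\cdot o$ with $g\in G$.
\end{proof}

If $\Lambda$ is finite, then so are all grand orbits of $F$. Otherwise $Z$ has genus at most one.

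\section{Complex analytic preliminaries}\label{S:prelim}

We normalize $dd^c$ by $dd^c\log|z|=\delta_0$. The Dirichlet seminorm is given by $\|\phi\|_D^2=-\int\bar\phi\,dd^c\phi$. For a probability measure $\nu$, let $u_\nu\le0$ be an upper semicontinuous potential, so that $dd^cu_\nu=\nu-\omega$ and $u_\nu(x)=\int\log|x-y|\,d\nu(y)+O(1)$. We call a measure \emph{polar} if it is carried by a polar set, and \emph{non-polar} if it charges no polar set. We shall use the following standard facts; see \cite{AH, Ransford} for the underlying theory.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P:dec} The restriction of $\nu$ to $\{u_\nu=-\infty\}$ is polar, and the rest of $\nu$ is non-polar. This decomposition commutes with $\pi_i^*$ and $F^*$, as does the decomposition into atomic and non-atomic parts.
\item\label{P:cap} Put $Ig(x)=\int g(y)|x-y|^{-1}d\omega(y)$. The polar sets are the null sets of the capacity $\operatorname{cap}(S)=\inf\{\|g\|_2^2:g\ge0,\ Ig\ge1\text{ on }S\}$. A continuous $f\in W^{1,2}$ satisfies $|f-\omega(f)|\le A\,I|\nabla f|$ everywhere. A sequence of continuous functions tending to $0$ in $W^{1,2}$ has a subsequence tending to $0$ outside a polar set.
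\item\label{P:energy} A signed measure $\sigma$ with $|\sigma(\phi)|\le\mathrm{const}\,\|\phi\|_{W^{1,2}}$ for all smooth $\phi$ vanishes on polar sets. If $\sigma$ is also positive, then $\log|x-y|$ is $\sigma\otimes\sigma$-integrable.
\item\label{P:Cartan} The diameters of the connected subsets of $\{u_\nu\le-h\}$ tend to $0$ uniformly as $h\to\infty$ (Cartan's lemma).
\item\label{P:trunc} The bounded truncations of $u_\nu-u_{\nu'}$ belong to $W^{1,2}$.
\item\label{P:mean} The mean of $|f|$ over a disc of radius $r\le1/e$ is at most $A\sqrt{\log(1/r)}\,\|f\|_{W^{1,2}}$.
\end{enumerate}

We also need a maximal inequality.

\begin{result}[Akcoglu, \cite{Akcoglu}]\label{R:Akcoglu}
If $T$ is a positivity-preserving linear contraction of an $L^2$ space, then $\big\|\sup_n\frac1n\sum_{k<n}T^k|f|\big\|_2\le2\|f\|_2$.
\end{result}

We end this section with two local lemmas. The second is a variant of B\"ottcher's construction.

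\begin{lemma}\label{L:fixed}
Let $D$ be conformally a disc and $W$ a Riemann surface. Let $p,q:W\to D$ be holomorphic, with $p$ proper and $q(W)\Subset D$. Then $p(w)=q(w)$ for some $w\in W$.
\end{lemma}

\begin{proof}
Identify $D$ with the unit disc. The holomorphic function $z\mapsto\prod_{p(w)=z}(z-q(w))$ has winding number $\deg p$ on circles close to $\partial D$. Hence it has a zero.
\end{proof}

\begin{lemma}\label{L:super}
Let $p,q:(\C,0)\to(X,z)$ be holomorphic germs of local degrees $a<b$, and let $m$ be a finite measure with $p^*m=q^*m$. Then there is a disc $U$ about $z$ such that $m(S)=0$ whenever $S\subset U\setminus\{z\}$ is a polar set, or a real-analytic Jordan curve that does not wind around $z$.
\end{lemma}

\begin{proof}
Choose coordinates in which $p(t)=t^a$ and $q(t)=t^b(1+O(t))$, and put $\lambda=b/a>1$. Lift $m$ by the exponential map to a measure $\tilde m$ on a left half-plane. It is preserved by $\tau(\zeta)=\zeta+2\pi i$ and by
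\[
 g(\zeta)=\log q(e^{\zeta/a})=\lambda\zeta+O(e^{\operatorname{Re}\zeta/a}).
\]
A half-plane far enough to the left is mapped univalently into itself by $g$. On it, the maps $L_k=\lambda^{-k}g^k$ stay uniformly close to the identity and converge uniformly to a univalent map $L$. On a smaller half-plane, the maps
\[
 g^{-k}\circ\tau^j\circ g^k=L_k^{-1}\circ(L_k+2\pi ij\lambda^{-k}),\qquad j\in\Z,
\]
are all defined, and they preserve $\tilde m$. Passing to limits, we see that $L_*\tilde m$ is invariant under all vertical translations in some left half-plane. The sets in question lift to polar sets or to countable unions of compact analytic curves. Their images under $L$ meet each vertical line in a set of length zero, so Fubini's theorem gives the claim.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}
Neither hypothesis of Theorem~\ref{T:main} can be dropped. An irrational rotation of $\widehat\C$ is elementary and preserves every radial measure. If $F$ is the adjoint of a rational map $f$ of degree at least $2$, then $d_t<d_0$, and every $f$-invariant measure is $F^*$-invariant.
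\hfill$\blacktriangleleft$
\end{example}

\begin{example}
Let $F^\dagger(z)=\{2z,\,2z+1\}$ on $\widehat\C$. Then $F$ is non-elementary and $\delta_\infty$ is branch-invariant. All paths starting in $\{|z|>1\}$ tend to $\infty$, so $\mu_F=\delta_\infty$. On the other hand, $\mu_{F^\dagger}$ is the length measure on $[-1,0]$. Thus $\mu_F$ can be atomic, and the canonical measure need not coincide with the branch-invariant one.
\hfill$\blacktriangleleft$
\end{example}

\begin{example}
A Hecke correspondence on a compact hyperbolic surface preserves the hyperbolic metric. So the area measure is branch-invariant, and no periodic point is repelling or attracting. The hypothesis on branch-invariant measures therefore cannot be dropped from Theorem~\ref{T:per}.
\hfill$\blacktriangleleft$
\end{example}

\section{Essential lemmas}\label{S:lem}

We begin with the rigidity statement announced in Section~\ref{S:intro}. Its first step adapts Sullivan's dimension count \cite{Sullivan}, and its second is in the spirit of the study of covering relations in \cite{McS}.

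\begin{lemma}\label{L:integral}
Suppose there is a non-constant real function $u\in W^{1,2}(X)$ such that $u\circ\pi_1-u\circ\pi_2$ is locally constant on $Y$. Then $F$ is elementary.
\end{lemma}

\begin{proof}
Assume that $F$ is not elementary. Replacing $F$ by $F+F^\dagger$ affects neither the hypothesis nor the conclusion, so we may suppose $F=F^\dagger$. The energy measure $E=du\wedge d^cu$ is finite, non-zero and branch-invariant. On a component of $Y$, the functions $u\circ\pi_1$ and $u\circ\pi_2$ therefore push $\pi_1^*E$ forward to the same multiple of $u_*E$. A finite non-zero measure on $\R$ is invariant under no non-trivial translation. Hence $u\circ\pi_1=u\circ\pi_2$.
\medskip

\noindent\textbf{Step 1.} \emph{An invariant vector field.}

For bounded Borel functions $f$ on $\R$, consider the Beltrami differentials $\beta_f=f(u)\,\bar\partial u/\partial u$, set equal to $0$ where $\partial u=0$. They satisfy $\pi_1^*\beta_f=\pi_2^*\beta_f$. They form an infinite-dimensional space, because $u_*E$ has no atoms. On vector fields, $\bar\partial$ has finite-dimensional cokernel. So the vector fields $\xi$ with $\bar\partial\xi=\beta_f$ for some $f$ also form an infinite-dimensional space. They belong to $W^{1,p}$ for all finite $p$, and so are H\"older continuous of every exponent less than $1$.

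Impose the finitely many conditions $\xi|_C=0$. Then $\pi_i^*\xi$ is continuous on $Y$ and vanishes exactly on $\pi_i^{-1}\{\xi=0\}$. The difference $\pi_1^*\xi-\pi_2^*\xi$ is a holomorphic vector field on $Y$, so finitely many further conditions make it vanish. We can thus fix a non-holomorphic $\xi$ with $\xi|_C=0$ and $\pi_1^*\xi=\pi_2^*\xi$.

The open set $\Omega=\{\xi\ne0\}$ is disjoint from $C$, and $\pi_1^{-1}(\Omega)=\pi_2^{-1}(\Omega)$. Both projections are unramified coverings over $\Omega$. Since $\bar\partial\xi=0$ almost everywhere on $\{\xi=0\}$, the function $u$ is non-constant on some component $\Omega_0$ of $\Omega$.
\medskip

\noindent\textbf{Step 2.} \emph{An invariant family of curves.}

Consider all holomorphic universal coverings from the upper half-plane $\Hp$ onto components of $\Omega$. Let $\sim$ be the equivalence relation generated by $\pi_1\circ\tilde\sigma\sim\pi_2\circ\tilde\sigma$, where $\tilde\sigma$ runs over the universal coverings of components of $\pi_1^{-1}(\Omega)$. It is compatible with composition on the right by $\operatorname{Aut}(\Hp)$. Fix a universal covering $\rho$ of $\Omega_0$, let $\mathcal R$ be its class, and put
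\[
 \Lambda=\{\lambda\in\operatorname{Aut}(\Hp):\rho\circ\lambda\in\mathcal R\}.
\]
This is a group, and it contains $\lambda$ whenever $\sigma$ and $\sigma\circ\lambda$ both lie in $\mathcal R$. In particular it contains the deck group of each $\sigma\in\mathcal R$. The grand orbit of $\rho(\zeta)$ is $\{\sigma(\zeta):\sigma\in\mathcal R\}$. The function $U=u\circ\sigma$ and the field $\sigma^*\xi$ do not depend on $\sigma\in\mathcal R$, so the closure $\overline\Lambda$ preserves them. As the field has no zeros, $\overline\Lambda$ has no elliptic elements. As $U$ is non-constant, $\overline\Lambda$ is not transitive.

Suppose $\Lambda$ were discrete. Take a disc $B\subset\Hp$ that is disjoint from its other translates and on which $U$ is non-constant. The maps $\sigma|_B$, $\sigma\in\mathcal R$, are injective, and their images are disjoint and have the same positive $E$-measure. Then $\mathcal R$ is finite and $F$ is elementary, contrary to our assumption. So the identity component $N$ of $\overline\Lambda$ is a hyperbolic or parabolic one-parameter group.

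We claim that $\overline\Lambda=N$. In the hyperbolic case, all other elements of the normalizer of $N$ are elliptic. In the parabolic case, take $N$ to be the group of real translations, so that $U$ is a function of $y=\operatorname{Im}\zeta$. If $\overline\Lambda\neq N$, then $U(ty)=U(y)$ for some $t>1$. The deck group of $\rho$ is a discrete group of affine maps. It thus has as a fundamental domain either $\Hp$, or a vertical half-strip, or a horizontal strip. In each case $U$ has infinite energy on that domain, which contradicts $E(\Omega_0)<\infty$. This proves the claim.

Fix an orbit $L$ of $N$, and identify $N$ with $\R$ by hyperbolic length along $L$. Since $E$ is finite and $U$ is $N$-invariant, the deck group of $\sigma\in\mathcal R$ is $\ell\Z$ for some $\ell>0$, and $E(\sigma(\Hp))=\kappa\ell$ with $\kappa>0$ independent of $\sigma$. The real-analytic Jordan curve $\gamma=\sigma(L)$ depends only on the component $\sigma(\Hp)$, and its hyperbolic length $\ell(\gamma)$ is $\ell$. We obtain a family $\Cur$ of disjoint Jordan curves with
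\begin{equation}\label{E:lengths}
 \sum_{\gamma\in\Cur}\ell(\gamma)<\infty .
\end{equation}
Each component of $\pi_2^{-1}(\gamma)$ is mapped by $\pi_1$ onto a member of $\Cur$. This makes $\Cur$ a connected, locally finite graph. The projections are local isometries, so the normalized length measure $m$ on $\bigcup\Cur$ is branch-invariant. The Schwarz lemma for $\Omega\subseteq X\setminus C$ gives $\diam\gamma\le A\,\ell(\gamma)$.

Let $K$ be a union of finitely many of the curves. In length parameters, a step from $K$ to $K$ has the form $t\mapsto\pm t+\beta$, with $\beta$ in a finite set. Hence there is an $s=s(K)$ such that, uniformly in $x$,
\begin{equation}\label{E:poly}
 \text{the paths of length $\le n$ from $x$ that stay in $K$ have $O(n^s)$ endpoints.}
\end{equation}
Since $F$ is not elementary, $\Cur$ must be infinite.
\medskip

\noindent\textbf{Step 3.} \emph{A closed path with unequal local degrees.}

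Fix $\delta_0>0$ so small that a Jordan curve of diameter less than $\delta_0$ bounds a domain of the same diameter in a coordinate disc. We call this domain its \emph{inside}. The insides of two such members of $\Cur$ are nested or disjoint. If $\delta_1>0$ is small enough, the following holds for the inside $D$ of any $\gamma\in\Cur$ with $\diam\gamma<\delta_1$. Each component $\tilde D$ of $\pi_2^{-1}(D)$ is a small Jordan domain, and, by the argument principle, $\pi_1$ maps $\tilde D$ properly onto the inside $D'$ of a member of $\Cur$. We say that $D'$ \emph{follows} $D$. If $D$ and $D'$ both miss $C$, then both projections are injective on $\tilde D$, and $\ell(\partial D)=\ell(\partial D')$.

The graph $\Cur$ contains an infinite simple path. By \eqref{E:lengths}, it yields distinct insides $D_0,D_1,\dots$ of diameter less than $\delta_1$, each following the previous one through some $\tilde D_k$. The lengths of their boundaries tend to $0$, so infinitely many $D_k$ contain the same point of $C$. After renumbering, $D_n\Subset D_0$ for some $n\geq 1$.

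Let $W$ be a component of the subset of $Y_n$ on which $w_k\in\tilde D_k$ for all $k$. Then $p=p_n$ and $q=q_n$ map $W$ properly onto $D_0$ and $D_n$. By Lemma~\ref{L:fixed}, there is a $w\in W$ with $p(w)=q(w)=:z$. Put $B_0=D_0$ and $B_{j+1}=q(W_j)$, where $W_j$ is the component of $p^{-1}(B_j)$ containing $w$. Taking the $n$ steps one at a time, we see by induction that $B_{j+1}$ is the inside of a member of $\Cur$, that $q:W_j\to B_{j+1}$ is proper, and that $z\in B_{j+1}\Subset B_j$. By \eqref{E:lengths}, $\ell(\partial B_j)\to0$, and the $B_j$ shrink to $z$. Let $a$ and $b$ be the local degrees of $p$ and $q$ at $w$. For large $j$ we have $a\,\ell(\partial B_j)=b\,\ell(\partial B_{j+1})$. Therefore $a<b$.
\medskip

\noindent\textbf{Step 4.} \emph{The grand orbit $O$ of $z$ is finite.}

Like $z$, every point of $O$ lies inside arbitrarily small members of $\Cur$. These have positive $m$-measure, so Lemma~\ref{L:super} shows that $z$ is isolated in $O$. As the projections are open and finite, every point of $O$ is isolated in $O$.

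Call the inside of a member of $\Cur$ \emph{private} if it contains exactly one point of $O$. Call a point of $O$ \emph{bad} if it lies in a private domain that meets $C$ or has diameter at least $\delta_1$. There are only finitely many bad points. Indeed, only finitely many curves have diameter at least $\delta_1$, and private domains that contain a given point of $C$ are nested, so they contain the same point of $O$.

If $O$ were infinite, there would be an infinite path $x_0,x_1,\dots$ through distinct points of $O$, none of them bad. Let $D$ be a private domain containing $x_0$. It misses $C$ and has diameter less than $\delta_1$. So its lift through $w_1$ contains only one point of $\pi_2^{-1}(O)=\pi_1^{-1}(O)$. The domain $D'\ni x_1$ that follows $D$ is therefore private. It too misses $C$, whence $\ell(\partial D')=\ell(\partial D)$. Continuing, we find infinitely many curves of the same length. This contradicts \eqref{E:lengths}.
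\medskip

\noindent\textbf{Step 5.} \emph{Two incompatible estimates.}

Let $d^nr_n$ be the multiplicity of the diagonal in the graph of $F^n$. For $x,y\in O$, put $M(x,y)=d^{-1}\sum\sqrt{e_1(w)e_2(w)}$, the sum being over the $w$ with $\pi_2(w)=x$ and $\pi_1(w)=y$. The matrix $M$ is symmetric, and its norm is at most $1$ by the Cauchy--Schwarz inequality. If the norm were $1$, a positive Perron eigenvector $f$ would satisfy $e_1(w)f(\pi_1(w))^2=e_2(w)f(\pi_2(w))^2$ for all $w$ over $O$. By \eqref{E:degrees}, this contradicts $a<b$. So $\|M\|<1$.

A path from $z$ that lies under a component of $Y_n$ on which $p_n\equiv q_n$ has $\prod e_1(w_k)=\prod e_2(w_k)$, again by \eqref{E:degrees}. Its probability is thus $d^{-n}\prod\sqrt{e_1(w_k)e_2(w_k)}$. Hence $r_n\le M^n(z,z)\le\|M\|^n$.

On the other hand, let $0<\varepsilon<1/2$, and let $K$ be a finite union of curves with $m(K)\ge1-\varepsilon$. The operator $P_K=1_KP1_K$ is self-adjoint on $L^2(m)$, and $\langle P_K1,1\rangle\ge1-2\varepsilon$. By the spectral theorem and Jensen's inequality, $\langle P_K^{2n}1,1\rangle\ge(1-2\varepsilon)^{2n}$. So for uncountably many $x$, the random path from $x$ stays in $K$ for $2n$ steps with probability at least $(1-2\varepsilon)^{2n}$. For $x$ outside a countable set, $\Prob_x(x_{4n}=x)=r_{4n}$, and the transition probabilities on the grand orbit of $x$ are symmetric. By \eqref{E:poly} and the Cauchy--Schwarz inequality,
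\[
 r_{4n}=\sum_y\Prob_x(x_{2n}=y)^2\ge\mathrm{const}\cdot n^{-s}(1-2\varepsilon)^{4n}.
\]
For small $\varepsilon$ this contradicts $r_n\le\|M\|^n$.
\end{proof}

Let $m$ be a branch-invariant probability measure, so that $d_0=d$. Then
\begin{equation}\label{E:cocycle}
 u_m\circ\pi_1=u_m\circ\pi_2+c,
\end{equation}
where $c$ is smooth on $Y$, because $dd^cc=\pi_2^*\omega-\pi_1^*\omega$. On $Y_n$, put $c_n=c(w_1)+\dots+c(w_n)$. Thus $u_m\circ q_n=u_m\circ p_n+c_n$.

\begin{lemma}\label{L:drift}
If the branch-invariant probability measure $m$ is polar and non-atomic, then $\max_{Y_n}|c_n|=o(n)$.
\end{lemma}

\begin{proof}
Write $u=u_m$. By the symmetry between $F$ and $F^\dagger$, it suffices to rule out that, for some $\varepsilon>0$, there are arbitrarily long paths with $c_n\le-3\varepsilon n$. We make the following choices in turn, using \ref{P:Cartan} for $k_0$ and $k_1$.
\begin{itemize}
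\item $\delta>0$ is such that $c$ oscillates by at most $\varepsilon$ on each connected subset of $Y$ whose image under $\pi_2$ has diameter at most $\delta$.
\item $k_0$ is such that connected subsets of $\{u\le-\varepsilon k_0\}$ have diameter at most $\delta$.
\item $\rho>0$ is so small that, for $k\le k_0$ and each disc $D$ of radius $\rho$, the image under $q_k$ of each component of $p_k^{-1}(D)$ has diameter at most $\delta$. (Here $p_0=q_0=\mathrm{id}_X$.)
\item $k_1\geq 1$ is such that connected subsets of $\{u\le-\varepsilon k_1\}$ have diameter less than $\rho/4$.
\end{itemize}

Along a path as above, the sums $\sum_{k\le j}(c(w_k)+2\varepsilon)$ go from $0$ to at most $-\varepsilon n$ with bounded increments. So the number of indices $j$ at which this sum is not exceeded at any later index tends to infinity with $n$. For large $n$, two such indices $j<l$ satisfy $l-j\ge k_1$ and $|x_j-x_l|<\rho/4$. Keeping only the part between them, we get a path of some length $n\ge k_1$ with $|x_0-x_n|<\rho/4$ and $c_k\le-2\varepsilon k$ for all $k\le n$.

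Let $D$ be the disc of radius $\rho$ about the starting point, and let $W$ be a component of $p_n^{-1}(D)$ passing over this path. Suppose $\diam x_i(W)\le\delta$ for all $i<k$. Then, on $W$,
\begin{equation}\label{E:descent}
 u\circ x_k\le u\circ x_0-\varepsilon k\le-\varepsilon k .
\end{equation}
Thus $\diam x_k(W)\le\delta$, by the choice of $k_0$ if $k\ge k_0$ and by that of $\rho$ otherwise. By induction, \eqref{E:descent} holds for $k=n$. So $\diam q_n(W)<\rho/4$, and $q_n(W)\Subset D$.

Lemma~\ref{L:fixed} gives $w\in W$ with $p_n(w)=q_n(w)=:z$. By \eqref{E:descent}, $u(z)=-\infty$, so $z\in\supp(m)$. Let $a$ and $b$ be the local degrees of $p_n$ and $q_n$ at $w$. If $a<b$, then Lemma~\ref{L:super} shows that the polar measure $m$ vanishes on a punctured neighbourhood of $z$. Then $z$ is an atom. If $a\ge b$, then there is a $\theta\in(0,1)$ such that, by \eqref{E:descent},
\[
 \sup_{B(z,\theta r)}u\le\sup_{B(z,r)}u-\varepsilon n\quad\text{for all small }r.
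\]
So $u$ has a positive Lelong number at $z$, and again $z$ is an atom. Both cases contradict the hypothesis.
\end{proof}

\begin{lemma}\label{L:unique}
A non-elementary correspondence has at most one branch-invariant probability measure. That measure is either non-atomic or carried by a finite grand orbit.
\end{lemma}

\begin{proof}
The atoms of a branch-invariant measure satisfy $e_1(w)\,m\{\pi_1(w)\}=e_2(w)\,m\{\pi_2(w)\}$. An infinite grand orbit contains an infinite connected subset that misses $C$, and the masses are constant on it. So only finite grand orbits carry atoms. By \ref{P:dec}, every branch-invariant measure is a countable sum of branch-invariant measures of three kinds: non-polar; polar and non-atomic; and carried by one finite grand orbit. It suffices to show that any two probability measures $m,m'$ of these kinds are equal.

Put $v=u_m-u_{m'}$, and let $c,c'$ be as in \eqref{E:cocycle}. The function $c-c'=v\circ\pi_1-v\circ\pi_2$ is harmonic, hence locally constant. If it vanishes identically, then Lemma~\ref{L:integral} and \ref{P:trunc} show that $v$ is constant, so $m=m'$. Suppose instead that it equals $\kappa\ne0$ on a component $Y'$ of $Y$. We rule out each case.

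If $m$ is non-polar, then $v$ is finite $m$-almost everywhere, and $v_*m$ is invariant under translation by $\kappa$. This is impossible.

If $m$ is polar and non-atomic, then Lemma~\ref{L:drift} gives $u_{m'}(x_n)=u_{m'}(x_0)-\kappa n+o(n)$ along paths with all $w_k\in Y'$. Fix a point where $u_{m'}$ is finite, and use it as $x_0$ if $\kappa<0$ and as $x_n$ if $\kappa>0$. For large $n$ this contradicts $u_{m'}\le0$.

By symmetry, there remains the case where $m$ and $m'$ are distinct and finitely supported. Then $\partial v$ is a meromorphic $1$-form with $\pi_1^*\partial v=\pi_2^*\partial v$. Its poles are simple and form a non-empty finite set $O$ with $\pi_1^{-1}(O)=\pi_2^{-1}(O)$. Near each $y\in O$, choose a coordinate $z_y$ in which $\partial v=t_y\,dz_y/z_y$. Near $O$, a step of $F$ or $F^\dagger$ changes a suitable determination of $t_y\log z_y$ by one of finitely many constants. Counting from a generic point sufficiently close to $O$, we find that $N_F(n)$ grows polynomially. This is a contradiction.
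\end{proof}

The next lemma plays the role that the invariance principle \cite{Furstenberg, Ledrappier} plays for random matrices. It needs no integrability assumption at the critical points.

\begin{lemma}\label{L:polar}
A polar, non-atomic, $F^*$-invariant probability measure $\nu$ is branch-invariant.
\end{lemma}

\begin{proof}
Put $\nu_i=\pi_i^*\nu$. Both projections push $\nu_2$ forward to $d\cdot\nu$. Hence $\nu_2\le d\cdot\nu_1$, and we can write $\nu_2=J\nu_1$. For a measure $\sigma$ on $X$ or $Y$, and $t\ge1$, put
\[
 S_t^\sigma(x)=\int\min\Big(t,\log\frac1{|x-y|}\Big)\,d\sigma(y)=\int_0^t\sigma(B(x,e^{-s}))\,ds .
\]
Uniformly in $w\in Y$ and $y\in X$, and counting multiplicities,
\[
 \sum_{\pi_i(w')=y}\log|w-w'|=\log|\pi_i(w)-y|+O(1).
\]
So the ratio of $S_t^{\nu_i}(w)$ to $S_t^\nu(\pi_i(w))$ lies between two positive constants. For fixed $w$ with $e_i(w)=1$, the difference of these two quantities is bounded in $t$. By \ref{P:dec}, they tend to infinity for $\nu_2$-almost every $w$. The Besicovitch differentiation theorem now gives
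\[
 h_t:=\log S_t^\nu\circ\pi_2-\log S_t^\nu\circ\pi_1\longrightarrow\log J\qquad\nu_2\text{-almost everywhere.}
\]
Also $h_t\ge-\log H-A$, where $H(w)=\sup_r\nu_1(B(w,r))/\nu_2(B(w,r))$. The maximal inequality $\nu_2\{H>s\}\le A/s$ shows that $\log H$ is $\nu_2$-integrable. Since $\int h_t\,d\nu_2=0$, Fatou's lemma yields $\int J\log J\,d\nu_1\le0$. But $J\log J\ge J-1$, with equality only if $J=1$, and $\int(J-1)\,d\nu_1=d-d_0\ge0$. Hence $J=1$ almost everywhere.
\end{proof}

\begin{lemma}\label{L:energy}
Let $m$ be a branch-invariant probability measure, and let $\mu$ be a limit point of $\frac1n\sum_{k<n}\mu_k$. Then $\pi_1^*\mu-\pi_2^*\mu$ vanishes on polar sets. If $m$ is polar and non-atomic, then $\mu$ is branch-invariant.
\end{lemma}

\begin{proof}
By \eqref{E:cocycle}, $Q^ku_m=u_m+\psi_k$, where $\psi_k$ is continuous, belongs to $W^{1,2}$, and satisfies $dd^c\psi_k=\omega-\mu_k$. On $Y$, put
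\[
 h_k=(Q^{k+1}u_m)\circ\pi_1-(Q^ku_m)\circ\pi_2=c+\psi_{k+1}\circ\pi_1-\psi_k\circ\pi_2 .
\]
Then $(\pi_1)_*h_k=0$ and $dd^ch_k=\pi_2^*\mu_k-\pi_1^*\mu_{k+1}$. On $Y_n$ we have
\[
 c_n=h_0(w_1)+\dots+h_{n-1}(w_n)-\psi_n(x_n).
\]
These terms are orthogonal for the Dirichlet inner product. Indeed, the terms after $h_{k-1}(w_k)$ factor through the map $Y_n\to Y_{n-k}$ that forgets the first $k$ steps (where $Y_0=X$), and $h_{k-1}(w_k)$ sums to zero over the fibres of that map. Therefore
\[
 d^{n-1}\sum_{k<n}\|h_k\|_D^2\le\|c_n\|_D^2=\int_{Y_n}c_n\,(q_n^*\omega-p_n^*\omega)\le2d^n\max|c_n| .
\]
So $\bar h_n=\frac1n\sum_{k<n}h_k$ satisfies $\|\bar h_n\|_D^2\le2d\max|c_n|/n$, which is bounded. Along a subsequence, $dd^c\bar h_n\to\pi_2^*\mu-\pi_1^*\mu$. The first assertion follows from \ref{P:energy}, and the second from Lemma~\ref{L:drift}.
\end{proof}

Our last lemma is a version of the spectral gap of \cite{DKW}. Using the spectral radius in place of the norm is what weakens the hypothesis.

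\begin{lemma}\label{L:gap}
Suppose $F$ has no branch-invariant probability measure. Then $\|T^n\|\le A\lambda^n$ for some $\lambda\in(0,1)$. The measures $\mu_n$ converge to a non-polar $F^*$-invariant measure $\mu$ of finite logarithmic energy. For continuous $\phi\in W^{1,2}$,
\begin{equation}\label{E:gap}
 |\mu(\phi)|\le A\|\phi\|_{W^{1,2}},\qquad \|P^n\phi-\mu(\phi)\|_{W^{1,2}}\le A\lambda^n\|\phi\|_D .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $T$ has spectral radius $1$. Then $d_0=d$, and $T$ has an approximate eigenvalue of modulus $1$. Taking absolute values of approximate eigenvectors, we get unit vectors $f_j\ge0$ with $\langle Tf_j,f_j\rangle\to1$. By \eqref{E:T}, $\|f_j^{(1)}-f_j^{(2)}\|_2\to0$. So $\pi_1^*(f_j^2\omega)-\pi_2^*(f_j^2\omega)\to0$, and any limit point of $f_j^2\omega$ is branch-invariant. This contradiction proves the first claim.

It follows that $\|P^n\phi\|_D\le A\lambda^n\|\phi\|_D$. The density of $\mu_1$ is in $L^p$ for some $p>1$, so
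\begin{equation}\label{E:mu1}
 |(\mu_1-\omega)(\phi)|\le A\|\phi\|_D .
\end{equation}
Applying this to $P^n\phi$ shows that $\mu_n(\phi)=\omega(P^n\phi)$ converges, with error at most $A\lambda^n\|\phi\|_D$. The Poincar\'e inequality gives \eqref{E:gap}, and \ref{P:energy} gives the rest.
\end{proof}

\section{The proof of Theorem~\ref{T:main}}\label{S:main}

\begin{proof}[The proof of Theorem~\ref{T:main}]
Let $\mathcal H$ be the Hilbert space of complex $W^{1,2}$ functions modulo constants, with the norm $\|\cdot\|_D$. The operator $P$ is a contraction of $\mathcal H$. Put $\bar P_n=\frac1n\sum_{k<n}P^k$ and $\bar\mu_n=\frac1n\sum_{k<n}\mu_k$.
\medskip

\noindent\textbf{Step 1.} \emph{$P$ has no eigenvalue of modulus $1$ on $\mathcal H$.}

Suppose $Pu=\zeta u$ in $\mathcal H$, with $|\zeta|=1$ and $u$ non-constant. Expanding the square gives
\[
 \|u\circ\pi_1-\zeta\,u\circ\pi_2\|_D^2=(d_0-d)\|u\|_D^2\le0 .
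\]
So $u\circ\pi_1=\zeta\,u\circ\pi_2+\kappa_i$ on the $i$-th component of $Y$, with $\kappa_i$ constant. If $\zeta=1$, then Lemma~\ref{L:integral} applies to $\operatorname{Re}u$ or $\operatorname{Im}u$ and gives a contradiction.

Let $\zeta\neq1$. The image under $u$ of the energy measure of $u$ is a finite measure on $\C$ that is invariant under each map $z\mapsto\zeta z+\kappa_i$. It is invariant under no non-trivial translation, so all the $\kappa_i$ are equal. Adding a constant to $u$, we make them zero. By Lemma~\ref{L:integral}, $|u|$ is constant. Then $\eta=du/(iu)$ is a non-zero, real, closed $L^2$ form with $\pi_1^*\eta=\pi_2^*\eta$. The Hodge decomposition commutes with pull-back, so the exact part of $\eta$ vanishes, by Lemma~\ref{L:integral} again.

Thus $\pi_1^*-\pi_2^*$ has a non-trivial kernel on $H^1(X,\R)$. Consequently the homomorphism $(\pi_1)_*-(\pi_2)_*:\operatorname{Jac}(Y)\to\operatorname{Jac}(X)$ has a non-trivial cokernel $B$. The Abel--Jacobi map induces a non-constant holomorphic map $f:X\to B$ for which $f\circ\pi_1-f\circ\pi_2$ is locally constant. The fibres of $f$ have bounded size and $B$ is abelian. So $N_F(n)$ grows polynomially, a contradiction.

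We record two standard consequences for a contraction of a separable Hilbert space. By the mean ergodic theorem, $\bar P_n\to0$ strongly and $1-P$ has dense range. By the Koopman--von Neumann theorem, $P^n\to0$ weakly along a set $\mathcal N_0$ of density one.
\medskip

\noindent\textbf{Step 2.} \emph{The measure $\mu_F$, and part~$(c)$.}

Suppose first that there is a non-polar $F^*$-invariant probability measure $\nu$. For smooth $\phi$, the continuous functions $\bar P_n\phi-\bar\mu_n(\phi)$ are uniformly bounded and tend to $0$ in $W^{1,2}$. By \ref{P:cap} and dominated convergence, their $\nu$-integrals $\nu(\phi)-\bar\mu_n(\phi)$ tend to $0$. Thus $\bar\mu_n\to\nu$.

Suppose next that there is no such $\nu$. By Lemmas~\ref{L:gap} and~\ref{L:unique}, there is exactly one branch-invariant probability measure $m$. A limit point of $\bar\mu_n$ is $F^*$-invariant, so it is polar by \ref{P:dec}. By Lemma~\ref{L:energy} it is branch-invariant. Thus $\bar\mu_n\to m$.

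In both cases we define $\mu_F=\lim\bar\mu_n$. By Lemma~\ref{L:unique}, it is non-atomic or carried by a finite grand orbit.

Now let $\nu$ be a non-atomic $F^*$-invariant probability measure. To show that $\nu=\mu_F$ we may assume, by \ref{P:dec}, that $\nu$ is non-polar or polar. The first case was treated above. In the second, $\nu$ is branch-invariant by Lemma~\ref{L:polar}. Then so is $\mu_F$, by Lemma~\ref{L:energy}, and Lemma~\ref{L:unique} gives $\nu=\mu_F$. This proves~$(c)$.
\medskip

\noindent\textbf{Step 3.} \emph{Part~$(a)$.}

The measure $\mu_F$ is an extreme point of the compact convex set $\mathcal I$ of $F^*$-invariant probability measures. If $\mu_F$ is non-atomic, this follows from~$(c)$. Otherwise it charges every point of a finite grand orbit, so the Markov chain on that orbit is irreducible and has only one stationary law.

By \eqref{E:mu1}, $(\mu_{n+1}-\mu_n)(\phi)=(\mu_1-\omega)(P^n\phi)$ tends to $0$ along $\mathcal N_0$ for each smooth $\phi$. Consider the measures $\frac1n\sum_{k<n}\delta_{\mu_k}$ on the space of probability measures. Each of their limit points is therefore carried by $\mathcal I$, and has barycentre $\mu_F$. By extremality it is the Dirac mass at $\mu_F$. Hence $\mu_n\to\mu_F$ along a set $\mathcal N\subseteq\mathcal N_0$ of density one. For any other smooth probability measure $\nu$, the functional $\nu-\omega$ is bounded on $\mathcal H$. So $(\nu-\omega)(P^n\phi)\to0$ along $\mathcal N$, and $(a)$ follows.
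\medskip

\noindent\textbf{Step 4.} \emph{Part~$(b)$.}

For continuous $\phi\in W^{1,2}$, put $\phi^\sharp=\limsup_n|\bar P_n\phi-\bar\mu_n(\phi)|$. By Result~\ref{R:Akcoglu}, all the functions $|\nabla\bar P_n\phi|$ are dominated by one function $g$ with $\|g\|_2\le A\|\phi\|_D$. By \ref{P:cap}, $\phi^\sharp\le A\,Ig$ everywhere, and so
\[
 \operatorname{cap}\{\phi^\sharp>t\}\le A\,t^{-2}\|\phi\|_D^2\qquad(t>0).
\]
The function $\phi^\sharp$ does not change if we subtract $\psi-P\psi$ from $\phi$, with $\psi$ smooth. By Step~1, such a subtraction can make $\|\phi\|_D$ arbitrarily small. Hence $\phi^\sharp=0$ outside a polar set. Letting $\phi$ run through a countable, uniformly dense set of smooth functions, we obtain~$(b)$.
\end{proof}

\section{The proof of Theorem~\ref{T:exc}}\label{S:exc}

As in \cite{DKW}, we pass from a Sobolev estimate to a pointwise one by averaging over a very small disc. The new point is to stop each path when it first comes very close to $C$, and to use the same estimate to show that this rarely happens at late times.

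\begin{proof}[The proof of Theorem~\ref{T:exc}]
The first assertion follows from Lemma~\ref{L:gap}, with $\mu_F=\mu$. Let $\tau$ be the first time $k\ge0$ at which $x_k\in C$, and let $\tau_s$ be the first time at which $\dist(x_k,C)<e^{-s}$. Throughout, $s$ exceeds a large constant depending only on $F$.

If $\dist(y,C)\ge e^{-s}$, then the $d$ branches of $F^\dagger$ are holomorphic on $B(y,e^{-s}/2)$, with derivatives at most $e^{2s}$. So the paths of length $n\geq 1$ from $x$ with $\tau_s\ge n$ extend to distinct sheets of $p_n$ over $B=B(x,e^{-2s(n+1)})$. On each of these sheets, $q_n$ stays within $e^{-2s}$ of the endpoint of the path. For a Lipschitz function $\phi\ge0$, it follows that
\[
 \mathbb E_x[\phi(x_n);\,\tau_s\ge n]\le\inf_BP^n\phi+e^{-2s}\operatorname{Lip}(\phi).
\]
We bound the infimum by the mean, and use \ref{P:mean} and \eqref{E:gap}:
\begin{equation}\label{E:stopped}
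 \mathbb E_x[\phi(x_n);\,\tau_s\ge n]\le\mu(\phi)+A\lambda^n\sqrt{ns}\,\|\phi\|_D+e^{-2s}\operatorname{Lip}(\phi).
\end{equation}

First take $\phi=\min\{1,-s^{-1}\log\dist(\cdot,C)\}$. Its $W^{1,2}$ norm is at most $As^{-1/2}$, and its Lipschitz constant is at most $e^s$. Hence, for all $x\in X$ and $n\ge1$,
\begin{equation}\label{E:hit}
 \Prob_x(\tau_s=n)\le A\big(s^{-1/2}+\lambda^n\sqrt n\big).
\end{equation}
For fixed $x$ and $k$ there are finitely many paths of length $k$ from $x$. So the events $\{\tau_s=k\}$ and $\{\tau=k\}$ coincide for large $s$. Letting $s\to\infty$ in \eqref{E:hit}, we find a $k_0$ such that
\begin{equation}\label{E:late}
 \Prob_x(k_0<\tau<\infty)\le1/2\quad\text{for all }x\in X.
\end{equation}
Next put $s=n^4$. For any fixed $j$ and all large $n$, \eqref{E:hit} gives
\[
 \Prob_x(\tau_s<n)\le\Prob_x(\tau\le j)+A/n+A\sum_{k>j}\lambda^k\sqrt k .
\]
Combine this with \eqref{E:stopped} for a smooth $\phi$ with $0\le\phi\le1$. Letting $n\to\infty$ and then $j\to\infty$, we get
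\begin{equation}\label{E:limsup}
 \limsup_{n\to\infty}P^n\phi(x)\le\mu(\phi)+\Prob_x(\tau<\infty).
\end{equation}

Let $Z=\{x:\Prob_x(\tau<\infty)=1\}$. By \eqref{E:late}, $Z\subseteq\bigcup_{k\le k_0}F^k(C)$, so $Z$ is finite. Let $S$ be a finite set with $F^\dagger(S)\subseteq S$. Apply \eqref{E:limsup} at the points of $S$, with $\phi=1$ on $S$ and $\mu(\phi)$ arbitrarily small. This gives $S\subseteq Z$. So the union $\Exc$ of all such sets $S$ is finite.

If $y\in C$ is a recurrent state of the Markov chain, then every point accessible from $y$ lies in $Z$. These points form a finite backward invariant set, so $y\in\Exc$. Now let $a\notin\bigcup_nF^n(\Exc)$. A path from $a$ never meets $\Exc$, so it can only visit transient points of $C$. Almost surely it visits them finitely often. Applying \eqref{E:limsup} at the finitely many possible values of $x_j$, we get
\[
 \limsup_{n\to\infty}P^n\phi(a)\le\mu(\phi)+\Prob_a(x_k\in C\text{ for some }k\ge j).
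\]
The last term tends to $0$ as $j\to\infty$. The same argument applies to $1-\phi$, so $P^n\phi(a)\to\mu(\phi)$.

Conversely, if $a\in F^j(\Exc)$, then $d^{-n}(F^n)^*\delta_a$ gives mass at least $d^{-j}$ to $\Exc$ for all $n\ge j$. Since $\mu(\Exc)=0$, these measures do not converge to $\mu$.
\end{proof}

\section{The proof of Theorem~\ref{T:per}}\label{S:per}

We count inverse branches as in \cite{Lyubich}, but on exponentially small discs. Only a tiny fraction of the branches return to such a disc, so it is not enough to know that most branches contract. We get around this by building each cycle out of two halves.

\begin{proof}[The proof of Theorem~\ref{T:per}]
Let $\mu=\mu_F$ and $\lambda$ be as in Lemma~\ref{L:gap}, and put $r=\lambda^{n/10}$. Choose a maximal $r$-separated set $\{y_i\}$ in $X$. It has at most $Ar^{-2}$ points, and the discs $D_i=B(y_i,10r)$ have bounded overlap. Let $\{\chi_i\}$ be a smooth partition of unity with $\supp\chi_i\subset B(y_i,2r)$ and $|\nabla\chi_i|\le A/r$. Then $\|\chi_i\|_D\le A$. Put $t_i=\mu(\chi_i)$. Below, $k$ is either $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$, so that $r^{-4}\lambda^k\to0$.
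\medskip

\noindent\textbf{Step 1.} \emph{Most inverse branches contract.}

A \emph{sheet} over $D_i$ is a component of $p_k^{-1}(D_i)$ on which $p_k$ is injective. It defines a holomorphic map $g=q_k\circ p_k^{-1}$ on $D_i$. We call the sheet \emph{good} if $|g'|\le r$ on $B(y_i,4r)$. Let $(1-\beta_i)d^k$ be the number of good sheets over $D_i$. We claim that
\begin{equation}\label{E:bad}
 \sum_i\beta_i\le An .
\end{equation}

The map $Y_k\to Y_{k-1}$ that forgets the last step has degree $d$ and is ramified only over $q_{k-1}^{-1}(C)$. By induction, $p_k$ has at most $Akd^k$ ramification points, counted with multiplicity. A component of $p_k^{-1}(D_i)$ of degree $l\ge2$ contains at least $l-1\ge l/2$ of them. So the components that are not sheets contribute at most $Ak$ to $\sum\beta_i$. The sheets that meet $q_k^{-1}(C)$ contribute at most $A$.

Any other sheet gives a map $g:D_i\to X\setminus C$. By the Schwarz lemma, $|g'|\le A/r$ on $B(y_i,8r)$. We may therefore use the sub-mean value inequality in charts, on discs of radius comparable to $r$, to get
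\[
 \sup_{B(y_i,4r)}|g'|\le Ar^{-2}\int_{D_i}|g'|\,d\omega .
\]
The sum of the right-hand side over all $i$ and all these sheets is at most $Ar^{-2}d^k\|T^k1\|_1\le Ar^{-2}\lambda^kd^k$. So those that are not good contribute at most $Ar^{-3}\lambda^k=o(1)$. This proves \eqref{E:bad}.

Since $\mu$ has finite logarithmic energy,
\[
 \sum_it_i^2\le(\mu\otimes\mu)\{|x-y|\le4r\}=o\big(1/\log(1/r)\big)=o(1/n).
\]
As $0\le\beta_i\le1$, the Cauchy--Schwarz inequality and \eqref{E:bad} give
\begin{equation}\label{E:weighted}
 \sum_it_i\beta_i\to0 .
\end{equation}

\noindent\textbf{Step 2.} \emph{A lower bound for the repelling points.}

By \eqref{E:gap}, $\sum_j\|P^k\chi_j-t_j\|_1\le Ar^{-2}\lambda^k$. So there are points $a_i\in B(y_i,r)$ such that $\sum_j|P^k\chi_j(a_i)-t_j|\le Ar^{-4}\lambda^k$ for both values of $k$. For $k=\lfloor n/2\rfloor$, put
\[
 M_{ij}=d^{-k}\sum_{g\text{ good over }D_i}\chi_j(g(a_i)),
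\]
and define $M'_{ij}$ in the same way for $k=\lceil n/2\rceil$. Then $\sum_j(t_j-M_{ij})^+\le\beta_i+o(1)$ uniformly in $i$, and likewise for $M'$. Moreover,
\[
 M_{ij}M'_{ji}\ge t_it_j-t_i(t_j-M_{ij})^+-t_j(t_i-M'_{ji})^+ .
\]
Let $\phi\ge0$ be continuous. By \eqref{E:weighted},
\begin{equation}\label{E:trace}
 \liminf_{n\to\infty}\sum_{i,j}\phi(y_i)M_{ij}M'_{ji}\ge\mu(\phi).
\end{equation}

A non-zero term in the expansion of $M_{ij}M'_{ji}$ comes from good sheets $g$ over $D_i$ and $h$ over $D_j$, with $g(a_i)\in B(y_j,2r)$ and $h(a_j)\in B(y_i,2r)$. For large $n$, the map $g$ sends $B(y_i,4r)$ into $B(y_j,3r)$, and $h$ sends $B(y_j,4r)$ into $B(y_i,3r)$. So $h\circ g$ has a fixed point $z\in B(y_i,3r)$, where its derivative has modulus at most $r^2$. The point of the first sheet over $z$ and the point of the second over $g(z)$ together define a repelling periodic point $w\in Y_n$.

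Since $|g(a_i)-g(z)|$ and $|h(a_j)-z|$ are at most $8r^2$,
\[
 \chi_j(g(a_i))\,\chi_i(h(a_j))\le\chi_j(g(z))\,\chi_i(z)+Ar .
\]
A given $w$ determines $z$ and $g(z)$. It arises from boundedly many pairs $(i,j)$, and from at most one pair of sheets for each $(i,j)$. Its total weight in $\sum M_{ij}M'_{ji}$ is therefore at most $(1+Ar)d^{-n}$. Also $\phi(y_i)=\phi(z)+o(1)$, and there are $O(d^n)$ periodic points in all, by \eqref{E:count} below. Hence \eqref{E:trace} gives
\begin{equation}\label{E:lower}
 \liminf_{n\to\infty}d^{-n}\sum_{z\in\mathrm{Rep}_n}\phi(z)\ge\mu_F(\phi).
\end{equation}

\noindent\textbf{Step 3.} \emph{The total count.}

By the Lefschetz formula, the intersection number of the graph of $F^n$ with the diagonal is $d^n+d_0^n-2\operatorname{Re}\theta_n$, where $\theta_n$ is the trace of $(p_n)_*q_n^*$ on holomorphic $1$-forms. This operator is dominated pointwise by $d^nT^n$, so $\theta_n=O(\lambda^nd^n)$. The multiplicity of the diagonal in the graph is at most $d^n\|T^n\|$. Hence the isolated periodic points of period $n$ have total multiplicity
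\begin{equation}\label{E:count}
 d^n+d_0^n+O(\lambda^nd^n).
\end{equation}

If $d_0<d$, then \eqref{E:lower} already accounts for all but $o(d^n)$ of these points. If $d_0=d$, then $F^\dagger$ satisfies the same hypotheses as $F$, and its repelling periodic points are the attracting ones of $F$. So \eqref{E:lower} holds for $\mathrm{Att}_n$ and $\mu_{F^\dagger}$ as well, and the two lower bounds together account for all but $o(d^n)$ of the points. In either case the lower bounds must be limits, and the remaining points have total multiplicity $o(d^n)$.
\end{proof}

\end{document}
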